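\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\Int}{\mathrm{int}}
\newcommand{\Ext}{\mathrm{ext}}
\newcommand{\leak}{\mathrm{leak}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\EE}{\mathbb{E}}

\title{Deterministic Universally-Optimal Distributed Exact Min-Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm for exact weighted min-cut that takes $\poly(\log n)$ rounds of the Minor-Aggregation model. It yields deterministic CONGEST algorithms that take $\tO(D+\sqrt n)$ rounds on all networks, $\tO(D)$ rounds on excluded-minor networks, and a universally optimal number of rounds when the topology is known. Dory, Efron, Mukhopadhyay, and Nanongkai~[STOC'21] and Ghaffari and Zuzic~[PODC'22] reached these bounds with randomization. The algorithm also yields a deterministic PRAM algorithm with near-linear work and polylogarithmic depth.

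\smallskip
The step that needed randomness was tree packing. We construct $\poly(\log n)$ spanning trees such that, for every cut of weight $c\le\lambda\cdot\poly(\log n)$, the trees have on average at most $(2+\eps)c/\lambda$ edges in that cut. Here $\lambda$ is the min-cut value. The constant $2$ is best possible.

\smallskip
There are two main ingredients. The first is a deterministic expander decomposition with polylogarithmic overhead, which certifies expansion only for small cuts. The second is a procedure that grows a forest in $O(\log n)$ stages without increasing, from one stage to the next, the bound on how often it crosses a small cut.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{minimum cut} of a weighted graph is the least total weight of a set of edges whose deletion disconnects it. The fastest distributed and parallel algorithms for this problem follow Karger~\cite{Kar00}. They sample a sparse subgraph, pack a few spanning trees in it, and search the cuts that contain at most two edges of one of the trees. The search can be done deterministically, but the sampling is random. This paper removes that use of randomness at a polylogarithmic cost.

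\paragraph{Model.} In the CONGEST model, the network is a connected undirected graph $G=(V,E)$ with $n$ nodes, $m$ edges, and hop-diameter $D$. Nodes have distinct $O(\log n)$-bit IDs. In each synchronous round, $O(\log n)$ bits can cross each edge. Edge weights are positive integers bounded by $\poly(n)$ and are initially known to the endpoints. Every node must output the min-cut value $\lambda$ and its own side of one minimum cut. The notation $\tO(\cdot)$ hides $\poly(\log n)$ factors.

\paragraph{State of the art on distributed min-cut.} Ghaffari and Kuhn~\cite{GK13} and Nanongkai and Su~\cite{NS14} gave randomized $(2+\eps)$- and $(1+\eps)$-approximations in $\tO(D+\sqrt n)$ rounds. This running time is necessary in the worst case, up to polylogarithmic factors~\cite{GK13}. Sublinear exact algorithms for unweighted graphs followed~\cite{DHNS19,GNT20}. Dory, Efron, Mukhopadhyay, and Nanongkai~\cite{DEMN21} then solved the exact weighted problem in $\tO(D+\sqrt n)$ rounds. These exact algorithms are randomized as well. The deterministic algorithm of~\cite{NS14} takes $\tO((D+\sqrt n)\lambda^4)$ rounds. We know of no earlier deterministic algorithm that takes $o(n)$ rounds on low-diameter networks for unrestricted $\lambda$.

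\paragraph{Universal optimality.} Many networks allow faster algorithms than the worst case. The relevant parameter is the \emph{shortcut quality} $\SQ(G)$~\cite{GH16}. It is always $O(D+\sqrt n)$, and it is $\tO(D)$ when $G$ excludes a fixed minor~\cite{GH21}. Haeupler, Wajc, and Zuzic~\cite{HWZ21} proved that min-cut needs $\widetilde\Omega(\SQ(G))$ rounds on every network $G$, even if the nodes know the topology and only the weights are input. An $\tO(\SQ(G))$-round algorithm is therefore called \emph{universally optimal}.

\paragraph{The Minor-Aggregation model.} Such algorithms are usually written in the Minor-Aggregation model~\cite{ZGYHS22}. A round of this model contracts a set of edges and lets each resulting node compute aggregates, such as sums or minima. The cost of simulating a round in CONGEST is essentially the cost of \emph{part-wise aggregation}, which asks for one aggregate inside each of a family of disjoint connected node sets.

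The work closest to ours is that of Ghaffari and Zuzic~\cite{GZ22}, who solve exact min-cut in $\tO(1)$ Minor-Aggregation rounds. Their search for the best cut with at most two edges in a given tree is deterministic. Their tree packing is randomized, and the output is correct with high probability.

\paragraph{Our contributions.} Our main result obtains the same round complexity without randomness.

\begin{theorem}\label{thm:main}
An exact minimum cut of a weighted graph $G$ can be computed deterministically in $\tO(1)$ Minor-Aggregation rounds. Consequently, there are deterministic algorithms for exact weighted min-cut with the following guarantees:
\begin{itemize}\setlength\itemsep{0em}
\item $\tO(D+\sqrt n)$ CONGEST rounds on every network.
\item $\tO(D)$ CONGEST rounds on networks that exclude a fixed minor.
\item $\tO(\SQ(G))$ CONGEST rounds on every network whose topology is known to the nodes.
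\item $\tO(Q)$ CONGEST rounds on any class of networks that has a deterministic $Q$-round algorithm for part-wise aggregation.
\item $\tO(m)$ work and $\tO(1)$ depth on a PRAM.
\end{itemize}
\end{theorem}

The first three bounds match, up to polylogarithmic factors, lower bounds that hold even for randomized algorithms. To our knowledge, the last item is the first deterministic min-cut algorithm with near-linear work and polylogarithmic depth.

Our second contribution is the tree packing behind Theorem~\ref{thm:main}. It handles all cuts within a polylogarithmic factor of the minimum at once. Write $\partial S$ for the set of edges with exactly one endpoint in $S$.

\begin{theorem}\label{thm:packing}
Let $\alpha\ge1$ and $\eps>0$ satisfy $\alpha,1/\eps\le\poly(\log n)$. In $\tO(1)$ deterministic Minor-Aggregation rounds, one can compute spanning trees $T_1,\dots,T_t$ with $t=\tO(1)$ such that every $S\subseteq V$ with $w(\partial S)\le\alpha\lambda$ satisfies
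\[
\frac1t\sum_{i=1}^t|T_i\cap\partial S|\le(2+\eps)\,\frac{w(\partial S)}{\lambda}.
\]
\end{theorem}

The constant $2$ cannot be lowered. In an unweighted cycle, every single-node cut is minimum, and a spanning tree crosses these cuts $2-2/n$ times on average.

\paragraph{What remains open.} The strongest conceivable statement is a bound of $\tO(\SQ(G))$ rounds on every network of \emph{unknown} topology. We do not prove it. By Theorem~\ref{thm:main}, it would follow from the same bound for part-wise aggregation. That bound is open even for randomized algorithms on expanders; see the discussion in~\cite{HPRSZ24}. Likewise, the $n^{o(1)}$-type bounds of~\cite{GZ22} for unknown topologies use randomized shortcut constructions such as~\cite{HRG22}, which we do not derandomize. We have not optimized the polylogarithmic factors, and they are large.

\paragraph{Other related work.} Sequential min-cut has been derandomized. Kawarabayashi and Thorup~\cite{KT19} achieved near-linear time for simple graphs. For weighted graphs, Li~\cite{Li21} achieved almost-linear time, and Henzinger, Li, Rao, and Wang~\cite{HLRW24} achieved near-linear time. Recent preprints report deterministic linear time~\cite{GH26,NMC26}. Like our algorithm, the one in~\cite{GH26} uses lists of forests and multiplicative edge prices. All of these results concern sequential computation.

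In the parallel setting, Karger and Motwani~\cite{KM97} placed min-cut in NC, with a large polynomial amount of work. The algorithms with near-linear work and polylogarithmic depth~\cite{GG18,AB21}, including a pseudodeterministic one~\cite{AV25}, use randomness.

\section{An Overview of Our Methods}

Call a cut \emph{small} if its weight is at most $\alpha\lambda$. Call a forest \emph{thin} if it has $\tO(1)$ edges in every small cut. The empty forest is thin. We grow it into a thin spanning tree, and then turn that tree into the packing of Theorem~\ref{thm:packing}.

\paragraph{Expander layers for small cuts.} (Section~\ref{sec:layers}) We need clusters that no small cut can split evenly. Clusters of this kind are central in~\cite{KT19,HLRW24}. We find them by running short random walks, computed exactly, from sets of seed nodes. The difficulty is to choose the seeds deterministically.
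\begin{itemize}
\item \emph{Keeping the better half.} Suppose the walk from a seed set reaches almost all nodes with almost uniform density. Split the set in two. Then one half has nearly the same property, or a sweep finds a balanced sparse cut. We repeat this until one seed remains.
\item \emph{Certifying a core.} The last seed lies on one side of any cut. Going back up the chain of seed sets, we identify a large subset of each that must lie on the same side. This works if the seeds send little mass across the cut. A small cut carries little mass in total, so it can spoil only a minority of $\tO(1)$ disjoint chains.
\end{itemize}

\paragraph{Bundles and balanced forests.} (Section~\ref{sec:forests}) A \emph{bundle} is a set of edges that one connected node set can monitor. Given many bundles, we construct a forest that takes few edges from each. The bound on this number depends only logarithmically on the number of bundles, and not otherwise on how much they overlap. The method is a slow random walk with nearly pairwise independent steps, in the spirit of Ghaffari, Grunau, and Rozho\v{n}~\cite{GGR23}.

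\paragraph{Covering small cuts.} (Section~\ref{sec:covers}) Given a forest, we construct bundles such that each small cut with few forest edges is mostly covered by a few light bundles.
\begin{itemize}
\item \emph{Edges inside the trees.} In a depth-first order, the cut is a union of a few rectangles. Controlling a cut through the weights between pairs of laminar sets is an idea of Li~\cite{Li21}. The layers tell us which node set can monitor each rectangle. This cover is almost exact.
\item \emph{Edges between the trees.} We break the trees into pieces and compute layers on the contracted graph. This cover is crude, but it includes nearly all the weight between the trees.
\end{itemize}

\paragraph{From one thin forest to many.} (Section~\ref{sec:many}) We run multiplicative weights on the almost exact cover. This turns a thin forest into a list of forests that cross each small cut only $O(\alpha)$ times on average.

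\paragraph{Final step: growing the forest.} (Section~\ref{sec:final}) Extending a forest with the crude cover raises its crossing bound polynomially, which we cannot afford $\log n$ times. So we first pass to the list above, whose crossing bound does not depend on the old one. We then compute covers for every forest in the list and choose one new forest that is balanced for all of them. The weight between the trees halves, and the crossing bound stays the same.

\section{Preliminaries}

\textbf{Graphs.} We assume $n\ge2$. For an edge set $B$, let $w(B)$ be its weight, and let $\deg_B(v)$ be the weight of its edges at $v$. Minors keep parallel edges and drop loops. A \emph{forest} $F\subseteq E$ is regarded as a graph on all of $V$, with $c(F)$ trees. Let $\Int(F)$ be the set of edges of $G$ with both endpoints in one tree. Put $\Ext(F)=E\setminus\Int(F)$ and $W(F)=w(\Ext(F))$. If $c(F)\ge2$, then each tree is one side of a cut, so
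\begin{equation}\label{eq:count}
c(F)\le 2W(F)/\lambda .
\end{equation}

\noindent\textbf{Parameters.} From Section~\ref{sec:forests} on, we fix integers $\alpha\ge1$ and $1/\eps\ge100$, both at most $\poly(\log n)$. The nodes are also given an integer $\mu$ with $1\le\mu\le\lambda$. Put $\tau=\alpha\mu$. A set $\emptyset\ne S\subsetneq V$ is a \emph{small cut} if $w(\partial S)\le\tau$. A forest is \emph{$k$-thin} if it has at most $k$ edges in $\partial S$ for every small cut $S$.

Let $L=\lceil C\log_2 n\rceil$ for a large constant $C$. Node and edge IDs are then positive $L$-bit integers, and $w(E)\le2^L$. Every bundle system in the paper has at most $n\cdot\poly(L,\alpha,1/\eps)$ bundles, for a fixed polynomial. So we may also assume that the number of edges plus the number of bundles is at most $2^L$.

\subsection{The Minor-Aggregation model}

We use the model of~\cite{ZGYHS22,GZ22}. Nodes and edges are processors, and each edge knows the IDs of its endpoints. A round has three steps, and all values have $\tO(1)$ bits.
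\begin{enumerate}\setlength\itemsep{0em}
\item Each edge decides whether to be contracted for this round. This defines \emph{supernodes}.
\item The nodes of each supernode learn an aggregate of values that they supply.
\item Each edge between two supernodes learns their two aggregates and sends a value to each. The nodes of each supernode learn an aggregate of the values sent to it.
\end{enumerate}
An algorithm can thus be run on a minor of $G$, or on disjoint connected subgraphs at the same time. Contracting all edges gives global sums and minima. Bor\r{u}vka's algorithm extends a forest to a maximal forest within a given edge set in $O(\log n)$ rounds.

From now on, all algorithms are deterministic and ``rounds'' refers to this model. Arithmetic is exact. The terms of every sum that we aggregate have a common denominator with $\tO(1)$ bits. All local computations take $\tO(1)$ time.

\subsection{Results from prior work}

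A cut \emph{$2$-respects} a spanning tree if it contains at most two of its edges. In a \emph{heavy-light decomposition} of a rooted tree, each non-leaf node has one heavy edge, which leads to a child with a largest subtree. The other edges are light, and a path from the root has at most $\log_2n$ of them.

\begin{theorem}[Ghaffari and Zuzic~\cite{GZ22}]\label{thm:GZ}
Each of the following takes $\tO(1)$ rounds.
\begin{enumerate}\setlength\itemsep{0em}
\item[(a)] Rooting a tree at a given node, and computing sums over the descendants or the ancestors of every node.
\item[(b)] Computing a heavy-light decomposition. Each node learns its depth, and the depths and IDs of the endpoints of the light edges above it.
\item[(c)] Finding a lightest cut among those that $2$-respect a given spanning tree.
\end{enumerate}
\end{theorem}

\begin{theorem}[Simulation]\label{thm:sim}
One Minor-Aggregation round can be simulated deterministically by $\tO(1)$ CONGEST rounds and $\tO(1)$ part-wise aggregations. It can also be simulated deterministically on a PRAM with $\tO(m)$ work and $\tO(1)$ depth (\cite{GZ22} and \cite[Theorem~B.9]{RGHZL22}).

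Part-wise aggregation has deterministic CONGEST algorithms that take $\tO(D+\sqrt n)$ rounds in general and $\tO(D)$ rounds on excluded-minor networks (see~\cite{GZ22,GH21}). When the topology is known, it has a deterministic universally optimal algorithm, which takes $\tO(\SQ(G))$ rounds~\cite[Theorem~1.2]{HPRSZ24}.
\end{theorem}

\section{Expander Layers for Small Cuts}\label{sec:layers}

The goal of this section is to split the edges into a few \emph{layers}. In each layer but one, the edges of any small cut can be attributed to nodes of small total degree. In the remaining layer, all degrees are small. Put $q=(L+1)^2$.

\begin{theorem}\label{thm:layers}
Let $H$ be a minor of $G$, let $\tau>0$, and let $1\le\rho\le\poly(\log n)$. For some $\kappa=\poly(\rho,L)$ with $\kappa\ge1$, one can partition $E(H)$ into layers $E_0,\dots,E_q$ in $\tO(1)$ rounds such that:
\begin{enumerate}\setlength\itemsep{0em}
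\item[(a)] Parallel edges belong to the same layer.
\item[(b)] Every node $v$ has $\deg_{E_0}(v)\le\tau/\rho$.
\item[(c)] Let $S\subseteq V(H)$ satisfy $w(\partial_HS)\le\tau$, and let $i\ge1$. Then some node set $X$ contains an endpoint of every edge of $E_i\cap\partial_HS$ and satisfies $\sum_{v\in X}\deg_{E_i}(v)\le\kappa\tau$.
\end{enumerate}
\end{theorem}

\subsection{A sparse cut or a core}

We start with a statement about matrices. Let $P$ be a symmetric doubly stochastic matrix indexed by a set $Y$ of $N\le n$ \emph{terminals} with IDs. For $S\subseteq Y$, write $P(S)=\sum_{u\in S,\,v\notin S}P_{uv}$. Put $\varphi=1/(64L)$.

\begin{lemma}\label{lem:core}
There are $N_0,\kappa_0=\poly(\rho,L)$ and an algorithm that returns one of the following:
\begin{enumerate}\setlength\itemsep{0em}
\item[(i)] A set $X$ with $N/N_0\le|X|\le N/2$ and $P(X)\le\varphi|X|$.
\item[(ii)] A \emph{core} $Z$ with $|Z|\ge\frac{15}{16}N$ such that every $S\subseteq Y$ with $P(S)\le\rho$ satisfies
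\[\min\{|Z\cap S|,\,|Z\setminus S|\}\le\kappa_0P(S).\]
\end{enumerate}
It performs $\poly(\rho,L)$ operations. Each is a multiplication by $P$, an aggregate over $Y$, or a coordinate-wise operation.
\end{lemma}

\noindent\textbf{Notation.} The proof uses the parameters
\[
\eta=\frac1{2^{10}L},\quad \delta=\frac{\eta}{L+3},\quad \theta=\frac1{4L},\quad J=\frac1{\varphi\eta},\quad \ell=\frac{2J^2}{\delta},\quad K=\Big\lceil\frac{15\ell\rho}{\theta^2}\Big\rceil,\quad N_0=\frac K\delta .
\]
Let $A=\frac1\ell\sum_{i=0}^{\ell-1}P^i$. This matrix is also symmetric and doubly stochastic. For a nonempty $R\subseteq Y$, define
\[f_R=\frac N{|R|}\,A\one_R .\]
The vector $f_R$ is nonnegative and has mean $1$. We call $R$ \emph{$t$-spread} if $f_R<t$ on at most $\eta N$ terminals.

The next lemma is a sweep argument of the kind used for PageRank vectors~\cite{ACL06}.

\begin{lemma}\label{lem:sweep}
Suppose $f_R\ge t$ on at least $\eta N$ terminals, and $R$ is not $(t-\delta)$-spread. Then outcome (i) holds for the smaller side of one of the cuts $X_j=\{v:f_R(v)\ge t-j\delta/J\}$, where $0\le j<J$.
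\end{lemma}
\begin{proof}
Write $f=f_R$ and $z=\frac N{|R|}\one_R$. By assumption, both sides of every $X_j$ have at least $\eta N\ge N/N_0$ terminals.

Call a pair $\{u,v\}$ \emph{close} if $|f(u)-f(v)|\le\delta/J$. A close pair is separated by at most one $X_j$, and all pairs together have $P$-weight at most $N/2$. So for some $j$, close pairs contribute at most $N/(2J)$ to $P(X_j)$. Since $(I-P)f=(z-P^\ell z)/\ell$, we also have
\[
\sum_{u\in X_j,\ v\notin X_j}P_{uv}\,(f(u)-f(v))=\langle\one_{X_j},(I-P)f\rangle\le N/\ell .
\]
All terms on the left are nonnegative. Hence the pairs that are not close contribute at most $NJ/(\delta\ell)=N/(2J)$ to $P(X_j)$. In total, $P(X_j)\le N/J=\varphi\eta N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Suppose first that $N<N_0$. Compute and broadcast all entries of $P$. Join two terminals $u,v$ if $P_{uv}\ge\varphi/N$. If the resulting graph is disconnected, its smallest component satisfies (i). Otherwise every nontrivial $S$ has $P(S)\ge\varphi/N$, so $Z=Y$ satisfies (ii) for any $\kappa_0\ge N_0^2/\varphi$. From now on, assume $N\ge N_0$.

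\medskip\noindent\textbf{Step 1: building chains.} Whenever Lemma~\ref{lem:sweep} applies below, we evaluate its $J$ cuts and stop with outcome (i). We describe what happens if it never applies.

Take any $R$ with $|R|\ge(1-\delta)N$. The nonnegative vector $\one-A\one_R$ has mean at most $\delta$. So $f_R\ge A\one_R\ge1-2\delta$ on at least half of the terminals. By Lemma~\ref{lem:sweep}, $R$ is $(1-3\delta)$-spread.

Now let $R$ be $t$-spread with $|R|\ge2$. Split it at the median ID, found by binary search, into sets $R',R''$ whose sizes differ by at most one. The vector $f_R$ is a convex combination of $f_{R'}$ and $f_{R''}$. So one of these two is at least $t$ on at least $(1-\eta)N/2\ge\eta N$ terminals. By Lemma~\ref{lem:sweep}, that half is $(t-\delta)$-spread, and we continue with it.

After at most $L$ halvings we reach a single terminal. All sets on the way are $(1-\eta)$-spread. Discard those of size more than $\delta N/K$, noting that $\delta N/K\ge1$. What remains is a \emph{chain} $R_0\supset R_1\supset\dots\supset R_h=\{r\}$ with
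\[
h\le L,\qquad |R_i|\le3|R_{i+1}|,\qquad \frac{\delta N}{3K}\le|R_0|\le\frac{\delta N}K .
\]
We build $K$ chains in turn. Each construction starts from the terminals that lie in no earlier chain, and there are at least $(1-\delta)N$ of these. The chains are therefore disjoint.

\medskip\noindent\textbf{Step 2: building the core.} Consider one chain, and write $f_i=f_{R_i}$. We define subsets $Q_i\subseteq R_i$ in decreasing order of $i$, and put $g_i=\frac N{|R_i|}A\one_{Q_i}$. Start with $Q_h=\{r\}$. For $i<h$, let
\[
Y_i=\{v\in Y: g_{i+1}(v)\ge\theta,\ f_i(v)\le2\},\qquad Q_i=\{y\in R_i:(A\one_{Y_i})(y)\ge\theta\}.
\]
The chain \emph{approves} $v$ if $g_0(v)\ge1/2$. The core $Z$ consists of the terminals approved by at least half of the $K$ chains.

\medskip\noindent\textbf{The core is large.} Fix a chain, and let $b_i=1-|Q_i|/|R_i|$. Since $R_i$ is $(1-\eta)$-spread and $f_i$ has mean $1$,
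\[\sum_v(f_i(v)-1)_+=\sum_v(1-f_i(v))_+\le2\eta N .\]
Moreover, $g_i\le f_i$ and $\sum_v(f_i(v)-g_i(v))=b_iN$. Thus
\begin{equation}\label{eq:deficit}
\sum_v(1-g_i(v))_+\le(b_i+2\eta)N .
\end{equation}
Every $v\notin Y_i$ satisfies $f_i(v)\le\one[g_{i+1}(v)<\theta]+2(f_i(v)-1)_+$. Applying \eqref{eq:deficit} to $g_{i+1}$ gives
\[
\sum_{v\notin Y_i}f_i(v)\le\frac{b_{i+1}+6\eta}{1-\theta}\,N .
\]
By the symmetry of $A$, the left side equals $\frac N{|R_i|}\sum_{y\in R_i}(A\one_{Y\setminus Y_i})(y)$. Each $y\in R_i\setminus Q_i$ contributes more than $1-\theta$ to the latter sum. It follows that $b_i\le(b_{i+1}+6\eta)/(1-\theta)^2$.

Since $b_h=0$ and $(1-\theta)^{2L}\ge1/2$, we obtain $b_0\le12\eta L$. By \eqref{eq:deficit}, the chain approves all but $2(b_0+2\eta)N\le28\eta LN\le N/32$ terminals. Averaging over the chains gives $|Y\setminus Z|\le N/16$.

\medskip\noindent\textbf{Small cuts barely split the core.} Let $P(S)\le\rho$. By symmetry, assume $|S|\le N/2$. Let $\leak(y)$ be the sum of $A_{yv}$ over all $v$ on the opposite side from $y$. We have $\|P^i\one_S-\one_S\|_1\le i\|P\one_S-\one_S\|_1=2iP(S)$, and so
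\[
\sum_y\leak(y)=\|A\one_S-\one_S\|_1\le\ell P(S).
\]
Call a chain \emph{good} if $\xi:=\sum_{y\in R_0}\leak(y)<\theta^2/7$. The chains are disjoint, so at most $7\ell\rho/\theta^2<K/2$ of them are not good.

Fix a good chain, and let $S'\in\{S,Y\setminus S\}$ be the side that does not contain $r$. Observe that
\begin{equation}\label{eq:leak}
Q_i\cap S'=\emptyset\quad\Longrightarrow\quad\sum_{v\in S'}g_i(v)\le N\xi/|R_i| .
\end{equation}
We claim that $Q_i\cap S'=\emptyset$ for all $i$. This is clear for $i=h$. Suppose it holds for $i+1$, and that some $y$ lies in $Q_i\cap S'$. We have $A_{yv}\le\frac{|R_i|}Nf_i(v)$ for all $v$, and $f_i\le\frac2\theta g_{i+1}$ on $Y_i$. Therefore
\[
\theta\le(A\one_{Y_i})(y)\le\leak(y)+\frac{|R_i|}N\sum_{v\in Y_i\cap S'}f_i(v)
\le\xi+\frac2\theta\cdot\frac{|R_i|}{|R_{i+1}|}\,\xi\le\frac{7\xi}\theta<\theta .
\]
This contradiction proves the claim.

Apply \eqref{eq:leak} with $i=0$. The chain approves at most $2N\xi/|R_0|\le\kappa_1P(S)$ terminals of $S'$, where $\kappa_1=6K\ell/\delta$. If $S'=Y\setminus S$, then it approves at least $N/2-N/32\ge N/4$ terminals of $S'$, which forces $|S|\le2\kappa_1P(S)$. In either case, it approves at most $2\kappa_1P(S)$ terminals of $S$.

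Every terminal of $Z$ is approved by some good chain. Hence $|Z\cap S|\le2K\kappa_1P(S)$. We take $\kappa_0=\max\{2K\kappa_1,N_0^2/\varphi\}$.
\end{proof}

\subsection{Constructing the layers}

As in spectral sparsification~\cite{ST11}, we decompose the graph and then repeat on the removed edges. To handle unequal degrees, only the nodes of high degree act as terminals.

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
\textbf{Algorithm.} We proceed in iterations, each acting on the edges not yet assigned to a layer. In an iteration, the \emph{scale} of a non-isolated node is the least power of two that is at least its degree in these edges. The scale of an edge is the larger scale of its endpoints. We treat the $L+1$ possible scales $\Delta$ one after another.

If $\Delta<\tau/\rho$, all edges of scale $\Delta$ go to $E_0$. Otherwise, let $Y_\Delta$ be the set of nodes of scale $\Delta$, and call them terminals. Every edge of scale $\Delta$ has a terminal endpoint. We will remove some of these edges. A \emph{cluster} is a connected component, with at least one edge, of those that remain.

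For a cluster, let $w(u,v)$ denote the total weight of its edges between $u$ and $v$. For a non-terminal $u$, let $\hat d_u$ be its degree in the cluster, rounded up to a power of two. For distinct terminals $y,y'$ of the cluster, define
\[
P_{yy'}=\frac1\Delta\Big(w(y,y')+\sum_{u\text{ non-terminal}}\frac{w(y,u)\,w(u,y')}{\hat d_u}\Big).
\]
In each row these entries sum to at most $1$. Choose the diagonal so that $P$ is doubly stochastic. A multiplication by $P$ takes $O(1)$ rounds: the non-terminals form weighted sums over their edges, and then the terminals do.

Let $X$ be a set of terminals of the cluster. Suppose a non-terminal $u$ has weight $a$ to $X$ and weight $b$ to the other terminals. It contributes $ab/\hat d_u$ to $\Delta P(X)$, and this lies between $\frac14\min\{a,b\}$ and $\min\{a,b\}$. We conclude two things.
\begin{itemize}\setlength\itemsep{0em}
\item Any cut of the cluster that induces $X$ on the terminals has weight at least $\Delta P(X)$.
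\item Placing each non-terminal on its heavier side gives a cut of weight at most $4\Delta P(X)$.
\end{itemize}

Run Lemma~\ref{lem:core} in all clusters simultaneously. In outcome (i), extend $X$ to a cut as just described, remove the edges of that cut, and continue on the new clusters. In outcome (ii), the cluster is \emph{finished}, and we remove its edges at terminals outside the core. Once all clusters are finished, the surviving edges form a new layer. The removed edges pass to the next iteration.

\medskip\noindent\textbf{Runtime analysis.} Outcome (i) reduces the number of terminals per cluster by a factor of at most $1-1/N_0$. So all clusters finish after $O(N_0L)$ calls.

Outcome (i) removes weight at most $4\varphi\Delta=\Delta/(16L)$ per terminal of $X$. A terminal is on the smaller side at most $L$ times. Outcome (ii) removes weight at most $\Delta/16$ per terminal of the cluster. Thus scale $\Delta$ loses weight at most $\Delta|Y_\Delta|/8$.

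Each node of $Y_\Delta$ has degree more than $\Delta/2$. So $\sum_\Delta\Delta|Y_\Delta|$ is at most four times the weight present at the start of the iteration. That weight therefore halves in each iteration. After $L+1$ iterations no edge is left, and we have created at most $q$ layers besides $E_0$.

\medskip\noindent\textbf{Correctness analysis.} Every decision about an edge depends only on its endpoints, which gives (a). When an edge at $v$ first enters $E_0$, the degree of $v$ at the start of that iteration is less than $\tau/\rho$. This gives (b).

For (c), consider a layer of scale $\Delta\ge\tau/\rho$ and a finished cluster $C$. Let $c_C$ be the weight of the edges of $\partial_HS$ that $C$ had when it finished. Then $\sum_Cc_C\le\tau$, and the cut induced on the terminals of $C$ has $P$-value at most $c_C/\Delta\le\rho$. So one side $X_C$ of the cut induced on $C$ has at most $\kappa_0c_C/\Delta$ core terminals.

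Each surviving edge inside $X_C$ is incident to one of these terminals, so such edges have total weight at most $\kappa_0c_C$. The degrees of $X_C$ in the layer thus sum to at most $(2\kappa_0+1)c_C$. Take $X=\bigcup_CX_C$ and $\kappa=2\kappa_0+1$.
\end{proof}

\section{Bundles and Balanced Forests}\label{sec:forests}

We next construct forests that use few edges from each of many prescribed edge sets.

\begin{definition}
A \textbf{bundle system} consists of $\tO(1)$ partitions of $V$ into connected parts, and one edge set for each part, called its \textbf{bundle}. A bundle may be empty. Each edge of a bundle has an endpoint in the corresponding part and knows that it belongs to the bundle.
\end{definition}

By going through the partitions in turn, every bundle can compute a sum over its edges and send a value back to them, all in $\tO(1)$ rounds. A part may be given $\tO(1)$ bundles by repeating its partition. The union of $\tO(1)$ bundle systems is again a bundle system.

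\begin{theorem}\label{thm:forest}
There is $\Gamma=O(L^4/\eps)$ with the following property. Given a bundle system, a set $E'\subseteq E$, and a forest $F_0$, one can extend $F_0$ by edges of $E'$ to a forest $F$ in $\tO(1)$ rounds such that:
\begin{enumerate}\setlength\itemsep{0em}
\item[(a)] $W(F)\le w(E\setminus E')/(1-\eps)$.
\item[(b)] Every bundle $B$ contains at most $\Gamma\cdot(1+w(B)/\mu)$ edges of $F\setminus F_0$.
\end{enumerate}
\end{theorem}

It will be essential that $\Gamma$ does not depend on the number of partitions in the system. The proof rests on a substitute for sampling edges in proportion to their weights.

\begin{lemma}\label{lem:sample}
Given a bundle system and $\theta=\eps\mu/2$, one can compute $R\subseteq E$ in $\tO(1)$ rounds such that every bundle $B$ satisfies
\[|R\cap B|\le O(L^3)\cdot\max\{1,w(B)/\theta\},\qquad\text{and}\qquad R\cap B\ne\emptyset\ \text{ if }w(B)\ge\theta .\]
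\end{lemma}
\begin{proof}
Put $p=2L$, $\delta=1/(20p)$, $T=(2p+2)\cdot8/\delta^2$, and $\gamma=1/(3T)$. Note that $T=O(L^3)$.

We use a standard small family of sign vectors; see~\cite{AGHP92}. Let $\mathbb F$ be the smallest field of characteristic two with $|\mathbb F|\ge L/\gamma$. Read the ID of an edge $e$ as a polynomial $h_e$ of degree less than $L$. A \emph{seed} $(u,v,c)\in\mathbb F^2\times\{0,1\}$ defines the signs $\sigma_e=(-1)^{\langle h_e(u),v\rangle+c}$, where the inner product is taken on bit vectors. There are $\tO(1)$ seeds. For a uniform seed and $e\ne e'$,
\[\EE[\sigma_e]=0,\qquad \EE[\sigma_e\sigma_{e'}]=\Pr_u[h_e(u)=h_{e'}(u)]\le\gamma .\]

\noindent\textbf{Algorithm.} Each edge keeps two numbers, initially $x_e=w(e)$ and $y_e=1$. It is \emph{live} while $x_e<\gamma\theta$. For a bundle $B$, put $M_B=\max\{w(B),\theta\}$, and let $s_B$ be the power of two in $(M_B/2,M_B]$. Define
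\[
z_B=\frac{8\,(x(B)-w(B))}{s_B},\qquad \Psi=\sum_ey_e+\sum_B(1+z_B^p).
\]
A step with signs $\sigma$ updates every live edge by
\[x_e\gets x_e(1+\delta\sigma_e),\qquad y_e\gets y_e(1+\delta\sigma_e/2).\]
We take $T$ steps. In each, we try all seeds and use one that minimizes the new value of $\Psi$. The output $R$ is the set of edges that are not live at the end.

\medskip\noindent\textbf{Correctness analysis.} Initially $\Psi\le2^L$. We show that, while $\Psi\le2^p$, a step multiplies $\Psi$ by at most $1+1/T$. It follows that $\Psi\le3\cdot2^L\le2^p$ throughout.

If $\Psi\le2^p$, then $|z_B|\le2$. Hence
\begin{equation}\label{eq:error}
|x(B)-w(B)|\le M_B/4,\qquad x(B)\le\tfrac54M_B\le\tfrac52s_B .
\end{equation}
Let $\zeta$ be the change in $z=z_B$ under a uniform seed. Then $\EE[\zeta]=0$ and $|\zeta|\le20\delta=1/p$. Since live edges have $x_e<\gamma\theta$ and $\theta\le2s_B$,
\[
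\EE[\zeta^2]\le\frac{64\delta^2}{s_B^2}\big(\gamma\theta\,x(B)+\gamma\,x(B)^2\big)\le720\,\delta^2\gamma=\frac{1.8\,\gamma}{p^2}.
\]
Also $(|z|+1/p)^{p-2}\le3(1+z^p)$. Taylor's theorem now gives
\[
\EE[1+(z+\zeta)^p]\le1+z^p+\frac{p^2}2\cdot3(1+z^p)\,\EE[\zeta^2]\le(1+1/T)(1+z^p).
\]
Each $y_e$ is unchanged in expectation. So some seed achieves the claimed bound.

Every edge of $R$ has $x_e\ge\gamma\theta$. By \eqref{eq:error}, $|R\cap B|\le4TM_B/\theta$.

For the second property, use the inequality $(1+\delta\sigma_e)(1+\delta^2/8)\le(1+\delta\sigma_e/2)^2$. An edge that is live at the end was updated in all $T$ steps, and so
\[
x_e\le w(e)\,y_e^2\,(1+\delta^2/8)^{-T}\le w(e)\,2^{2p}\,2^{-(2p+2)}=w(e)/4 .
\]
If $w(B)\ge\theta$, then $x(B)\ge\frac34w(B)$ by \eqref{eq:error}. Thus some edge of $B$ is not live.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
\textbf{Algorithm.} Let $\theta=\eps\mu/2$. Start with $F=F_0$, and declare all its trees active. In each phase, let $E''$ consist of the edges of $E'$ between distinct active trees. Call an active tree \emph{poor} if its incident edges in $E''$ have weight less than $\theta$.

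If at least half of the active trees are poor, retire all the poor ones. Otherwise, intersect the given bundles with $E''$. Add one bundle for each active tree, consisting of its incident edges in $E''$. Apply Lemma~\ref{lem:sample}, and extend $F$ maximally by edges of $R\cap E''$. The merged trees remain active. We stop when no tree is active.

\medskip\noindent\textbf{Runtime analysis.} In a phase of the second kind, every active tree that is not poor merges with another active tree. So each phase reduces the number of active trees by at least a quarter. There are $O(L)$ phases.

\medskip\noindent\textbf{Correctness analysis.} Summing the bound of Lemma~\ref{lem:sample} over the phases gives (b).

A retired tree never changes again. Charge each edge of $E'\cap\Ext(F)$ to whichever of its two trees retired first, breaking ties arbitrarily. Each tree is charged less than $\theta$, so $W(F)\le w(E\setminus E')+\theta c(F)$. If $c(F)\ge2$, then \eqref{eq:count} gives $\theta c(F)\le\eps W(F)$, and (a) follows. If $c(F)=1$, then $W(F)=0$.
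\end{proof}

\section{Covering Small Cuts by Bundles}\label{sec:covers}

We say that an edge set is \emph{$(r,\omega)$-covered} by a bundle system if it is contained in the union of at most $r$ bundles whose weights sum to at most $\omega$. In this section, $F$ is a given forest and $k=\tO(1)$ is a positive integer. We cover the small cuts that have at most $k$ edges in $F$, treating $\Int(F)$ and $\Ext(F)$ separately.

When Theorem~\ref{thm:layers} has been applied to a minor, a \emph{star} is the set of edges of one layer at one node of that minor. The stars form a bundle system.

\subsection{Edges inside the trees}

\begin{theorem}\label{thm:inside}
There is $r=O(k^2L^4)$ for which one can compute, in $\tO(1)$ rounds, a bundle system with the following property. For every small cut $S$ with $|F\cap\partial S|\le k$, the set $\partial S\cap\Int(F)$ is $(r,\,w(\partial S)+\eps\mu)$-covered.
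\end{theorem}

\noindent\textbf{Labels.} Root each tree at its node of least ID, and compute a heavy-light decomposition. The \emph{label} of a node $v$ is the following sequence of $L$-bit fields:
\begin{itemize}\setlength\itemsep{0em}
\item the ID of its root;
\item for each light edge above $v$, from top to bottom, the depth of the upper endpoint and the ID of the lower endpoint;
\item the depth of $v$.
\end{itemize}
Pad the label with zeros to $b=(2L+2)L$ bits, and read it as an integer. Distinct nodes have distinct labels.

A \emph{dyadic interval} of level $i$ and index $x$ is a set of integers $[x2^i,(x+1)2^i)$. The strings that begin with the ID of a given root form a dyadic interval, which we call the \emph{block} of its tree.

A node is a descendant of $v$ exactly when its label agrees with that of $v$ up to the last light edge above $v$, and its next field is at least the depth of $v$. The $b$-bit strings with this property form an interval inside the block, and $v$ knows this interval. We call its two endpoints the \emph{marks} of the edge from $v$ to its parent.

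For a dyadic interval $I$ of level at least $1$, let $F_I$ be the set of edges of $F$ with a mark in $I$. For level $0$, let $F_I=\emptyset$.

\begin{lemma}\label{lem:interval}
If a dyadic interval $I$ lies in a block, then all nodes with labels in $I$ belong to one tree of $F_I$.
\end{lemma}
\begin{proof}
Take two such nodes and an edge on the path of $F$ between them. Exactly one of the two nodes is below this edge. So the interval of the edge contains exactly one of the two labels. One of its endpoints therefore lies weakly between these labels, and hence in $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inside}]
\textbf{Algorithm.} Put $r=(4kb)^2$ and $\nu=\eps\mu/r$. We go through all tuples $(i,j,p,a,a')$, where $0\le i,j\le b$, the number $p$ is one of the first $4kb+1$ primes, and $a,a'$ are residues modulo $p$. There are $\tO(1)$ such tuples.

For a tuple, let $F^*$ be the union of the sets $F_I$ over two families of intervals: those of level $i$ with index $\equiv a\pmod p$, and those of level $j$ with index $\equiv a'\pmod p$. Each edge can tell from its marks whether it is in $F^*$. Apply Theorem~\ref{thm:layers} to $G/F^*$ with parameters $\tau$ and $\rho=1$. Keep the stars of weight at most $\kappa\tau$.

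An edge whose endpoints have labels $x<x'$ gets the \emph{key} $(\lfloor x/2^i\rfloor,\lfloor x'/2^j\rfloor)$, a string of at most $2b$ bits. We refine each kept star into groups, starting from a single group. For each bit position in turn, split every group of weight more than $\nu$ according to that bit of the key. At most $\kappa\tau/\nu$ groups are split per position, so each star yields $\tO(1)$ groups. Each final group has weight at most $\nu$ or consists of edges with one common key. These groups, over all tuples, are the bundles.

\medskip\noindent\textbf{Correctness analysis.} Fix $S$. Call a dyadic interval $I$ \emph{clean} if $F_I\cap\partial S=\emptyset$. All intervals of level $0$ are clean. At each other level, at most $2k$ intervals are not clean.

A tree with no edge in $\partial S$ lies on one side of the cut. Partition the block of every other tree into maximal clean dyadic intervals. Each of these is a half of an interval that is not clean, so there are at most $4kb$ of them in total. By Lemma~\ref{lem:interval}, the nodes of each lie on one side of the cut.

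Consequently, $\partial S\cap\Int(F)$ is a disjoint union of at most $r$ sets $E(I,J)$. Here $I$ and $J$ are clean intervals in one block, $I$ precedes $J$, and $E(I,J)$ is the set of all edges between their nodes. It suffices to show that each such set lies in a bundle of weight at most $w(E(I,J))+\nu$.

Let $i,j$ be the levels of $I,J$. Consider the differences between the index of $I$ and the indices of the non-clean intervals of level $i$, and the same differences for $J$. These are at most $4k$ nonzero integers, each with at most $b$ prime factors. So one of our primes $p$ divides none of them. Let $a,a'$ be the indices of $I,J$ modulo $p$.

For this tuple, $F^*$ contains $F_I\cup F_J$ and avoids $\partial S$. Hence $S$ induces a cut of the same weight in $G/F^*$. By Lemma~\ref{lem:interval}, the edges of $E(I,J)$ are parallel edges of that cut. They lie in one layer by Theorem~\ref{thm:layers}(a). By (b) or (c), one of their two endpoints has a star of weight at most $\kappa\tau$ in that layer.

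Finally, $E(I,J)$ is exactly the set of edges with one particular key. It therefore lies in a single group of this star. That group has weight at most $\nu$ or is equal to $E(I,J)$.
\end{proof}

\subsection{Edges between the trees}

\begin{theorem}\label{thm:between}
There is $r'=\poly(k,\alpha,1/\eps,L)$ for which one can compute, in $\tO(1)$ rounds, a bundle system and a set $U\subseteq\Ext(F)$ with $w(U)\le\eps W(F)/32$ that have the following property. For every small cut $S$ with $|F\cap\partial S|\le k$, the set $(\partial S\cap\Ext(F))\setminus U$ is $(r',r'\mu)$-covered.
\end{theorem}

We may assume $W:=W(F)>0$. The \emph{volume} of a node set is the sum of $\deg_{\Ext(F)}(v)$ over its nodes. We break up the rooted trees of $F$ using the critical nodes of Gazit, Miller, and Teng~\cite{GMT88}.

\begin{lemma}\label{lem:twigs}
In $\tO(1)$ rounds, one can select at most $6W/\mu$ nodes, including all roots, such that each component of $F$ minus the selected nodes has volume less than $\mu$.
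\end{lemma}
\begin{proof}
Let $s(v)$ be the volume of the subtree of $v$, and let $j(v)=\lfloor s(v)/\mu\rfloor$. Call $v$ \emph{critical} if $j(v)\ge1$ and $j(v)>j(u)$ for every child $u$. Select the roots and the critical nodes.

If $j(v)\ge1$, then the subtree of $v$ has at most $2j(v)-1$ critical nodes. To see this by induction, consider the children $u$ with $j(u)\ge1$, whose $j$-values sum to at most $j(v)$. The bound is immediate if there are none or at least two. If there is exactly one, then either $j(u)\le j(v)-1$ or $v$ is not critical, and the bound holds again. The total volume is $2W$, so there are at most $4W/\mu$ critical nodes. By \eqref{eq:count}, there are at most $2W/\mu$ roots.

Let $v$ be the top node of a component of unselected nodes. If $j(v)=0$, the component has volume less than $\mu$. Otherwise, follow children with the same $j$-value until a critical node $u$ is reached. The component avoids the subtree of $u$, so its volume is at most $s(v)-s(u)<\mu$.
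\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:between}]
\textbf{Algorithm.} Apply Lemma~\ref{lem:twigs}, and call the components of unselected nodes \emph{twigs}. Form a minor $H$ by contracting every node into its nearest selected ancestor (itself, if selected) and keeping only the edges of $\Ext(F)$. Put
\[
\tau'=\tau+k\mu,\qquad \sigma=\frac{\eps\mu}{192(q+1)},\qquad \rho=\tau'/\sigma .
\]
Apply Theorem~\ref{thm:layers} to $H$ with parameters $\tau'$ and $\rho$. Let $U$ be the union of all stars of weight at most $\sigma$. The bundles are the stars and, for each twig, the set of its incident edges in $\Ext(F)$.

\medskip\noindent\textbf{Correctness analysis.} There are at most $(q+1)\cdot6W/\mu$ stars, so $w(U)\le\eps W/32$. By Theorem~\ref{thm:layers}(b), $E_0\subseteq U$.

Fix $S$. Let $S'\subseteq V(H)$ be the cut that places each node of $H$ on the side of its selected node. Call a twig \emph{damaged} if it contains the lower endpoint of an edge of $F\cap\partial S$. At most $k$ twigs are damaged, and their bundles have total weight at most $k\mu$.

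A node outside the damaged twigs is on the same side as its nearest selected ancestor. So, within $\Ext(F)$, the sets $\partial S$ and $\partial_HS'$ differ only in edges of those bundles. In particular, $w(\partial_HS')\le\tau'$.

It remains to cover $\partial_HS'\setminus U$. For each layer $i\ge1$, take the set $X$ from Theorem~\ref{thm:layers}(c). Its stars in that layer cover $E_i\cap\partial_HS'$ and have total weight at most $\kappa\tau'\le\kappa\rho\mu$. We need only those of weight more than $\sigma$, and there are at most $\kappa\rho$ of them. So $r'=k+q\kappa\rho$ suffices.
\end{proof}

\section{From One Thin Forest to Many}\label{sec:many}

We now replace a thin forest by a list of forests whose average crossing number does not depend on how thin the input was.

\begin{theorem}\label{thm:many}
Given a $k$-thin forest $F$ with $k=\tO(1)$, one can compute forests $F_1,\dots,F_t$ with $t=\tO(1)$ in $\tO(1)$ rounds such that $W(F_i)\le2W(F)/\eps$ for all $i$, and every small cut $S$ satisfies
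\[
\frac1t\sum_{i=1}^t|F_i\cap\partial S|\le(2+16\eps)\,\frac{w(\partial S)}\lambda .
\]
\end{theorem}

In particular, if $F$ is a spanning tree, then so is every $F_i$. We use the multiplicative-weights method for packing problems~\cite{PST95}, with one constraint for each bundle. Its oracle is a version of Kruskal's algorithm that keeps all bundles balanced.

\begin{lemma}\label{lem:oracle}
Suppose we are given a forest $F$, a bundle system whose bundles have weight at most $2\tau$, prices $\pi_e\ge0$, and $\Omega>0$ with $\sum_e\pi_ew(e)\le\Omega$. In $\tO(1)$ rounds, one can find a forest $F'\subseteq\Int(F)$ with
\[
\pi(F')\le(2+8\eps)\,\Omega/\lambda,\qquad W(F')\le2W(F)/\eps,\qquad |F'\cap B|\le M\ \text{ for every bundle }B .
\]
Here $M=\tO(1)$ is an integer that does not depend on the prices.
\end{lemma}
\begin{proof}
\textbf{Algorithm.} Write $W=W(F)$. Let $p^*=\eps\Omega/W$ if $W>0$, and let $p^*=\Omega$ otherwise. Define thresholds
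\[p_j=(1+\eps)^j\,\frac{\eps\Omega}{n\,w(E)},\]
and let $J$ be the first index with $p_J\ge p^*$. Then $J=O(L/\eps)$ and $p_J\le(1+\eps)p^*$.

Start with the empty forest. In stage $j=0,\dots,J$, extend it by Theorem~\ref{thm:forest} with $E'=\{e\in\Int(F):\pi_e\le p_j\}$. Let $F^{(j)}$ be the result, and return $F'=F^{(J)}$.

\medskip\noindent\textbf{Correctness analysis.} Each bundle receives at most $(J+1)\Gamma(1+2\alpha)$ edges, which gives $M$.

Let $u_j$ be the total weight of the edges with price more than $p_j$. By Theorem~\ref{thm:forest}(a),
\[W(F^{(j)})\le(W+u_j)/(1-\eps).\]
If $W>0$, then $u_J\le\Omega/p^*=W/\eps$. If $W=0$, then $u_J=0$, because all weights are at least $1$ and so no price exceeds $\Omega$. In both cases $W(F')\le2W/\eps$.

At most $c(F^{(j)})-1$ edges are added after stage $j$. By \eqref{eq:count}, this is at most $2W(F^{(j)})/\lambda$. An edge added in stage $j$ has price at most $p_j$, and hence
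\[
\pi(F')\le np_0+\frac2{(1-\eps)\lambda}\sum_{j<J}(p_{j+1}-p_j)(W+u_j).
\]
We bound the terms separately. First, $np_0\le\eps\Omega/\lambda$. Second, $\sum_{j<J}(p_{j+1}-p_j)W\le p_JW\le(1+\eps)\eps\Omega$. Third,
\[
\sum_{j<J}(p_{j+1}-p_j)u_j\le\sum_ew(e)\,(1+\eps)\pi_e\le(1+\eps)\Omega .
\]
Altogether, $\pi(F')\le\big(\eps+2(1+\eps)^2/(1-\eps)\big)\Omega/\lambda\le(2+8\eps)\Omega/\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
\textbf{Algorithm.} Compute the bundle system of Theorem~\ref{thm:inside}. Replace each bundle of weight more than $2\tau$ by the empty set; no such bundle is used in the covers. Put $\nu=\eps\mu/r$, and give each bundle the capacity
\[c_B=\nu\,(\lfloor w(B)/\nu\rfloor+1)\in(w(B),\,w(B)+\nu].\]
The ratios $c_B/\nu$ are integers of size $\tO(1)$, so the numbers below have common denominators with $\tO(1)$ bits.

Each bundle keeps a multiplier $\omega_B$, initially $1$. Let $t=\lceil LM\tau/(\eps^2\nu)\rceil$. For $i=1,\dots,t$, set
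\[\Omega=\sum_B\omega_B,\qquad \pi_e=\sum_{B\ni e}\omega_B/c_B .\]
Then $\sum_e\pi_ew(e)\le\Omega$. Let $F_i$ be the forest returned by Lemma~\ref{lem:oracle}, and update
\[
\omega_B\gets\omega_B(1+\eps g_{B,i}),\qquad\text{where }\ g_{B,i}=\frac{\nu\,|F_i\cap B|}{Mc_B}\in[0,1].
\]

\noindent\textbf{Correctness analysis.} The bound on $W(F_i)$ comes from Lemma~\ref{lem:oracle}. Step $i$ increases $\Omega$ by $\eps\nu\,\pi(F_i)/M$, which is at most $\eps\nu(2+8\eps)\Omega/(M\lambda)$. Initially $\Omega\le2^L$. For $g\in[0,1]$ we have $\ln(1+\eps g)\ge\eps g/(1+\eps)$. Comparing the final $\omega_B$ with the final $\Omega$ gives
\[
\frac\eps{1+\eps}\sum_{i=1}^tg_{B,i}\le L+t\cdot\frac{\eps\nu(2+8\eps)}{M\lambda}.
\]
If a small cut exists, then $\lambda\le\tau$. Our choice of $t$ then yields
\[
\frac1t\sum_{i=1}^t|F_i\cap B|\le(1+\eps)\,c_B\Big(\frac{2+8\eps}\lambda+\frac\eps\tau\Big)\le(1+\eps)(2+9\eps)\,\frac{c_B}\lambda .
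\]
Let $S$ be a small cut. Since $F_i\subseteq\Int(F)$, the cover from Theorem~\ref{thm:inside} contains $F_i\cap\partial S$. The capacities of its bundles sum to at most $w(\partial S)+2\eps\mu\le(1+2\eps)w(\partial S)$. Sum the last display over these bundles, and use $(1+\eps)(2+9\eps)(1+2\eps)\le2+16\eps$.
\end{proof}

\section{General Tree Packing and Min-Cut}\label{sec:final}

It remains to find a thin spanning tree. The key point of the next lemma is that its input and output obey the same bound $k^*$.

\begin{lemma}\label{lem:grow}
There is $k^*=\poly(\alpha,1/\eps,L)$ such that, given a $k^*$-thin forest $F$, one can compute a $k^*$-thin forest $F^+$ with $W(F^+)\le W(F)/2$ in $\tO(1)$ rounds.
\end{lemma}
\begin{proof}
Let $r$ and $r'$ be the values in Theorems~\ref{thm:inside} and~\ref{thm:between} for $k=6\alpha$. Define
\[r_1=r+r'+\alpha+1,\qquad k^*=\lceil2\Gamma r_1(L+1)\rceil .\]
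These numbers depend only on $\alpha$, $\eps$, and $L$.

\medskip\noindent\textbf{Algorithm.}
\begin{enumerate}\setlength\itemsep{0em}
\item Apply Theorem~\ref{thm:many} to $F$ with $k=k^*$, obtaining $F_1,\dots,F_t$.
\item Apply Theorems~\ref{thm:inside} and~\ref{thm:between} to each $F_i$ with $k=6\alpha$. Let $\calB_i$ be the union of the two bundle systems, and let $U_i$ be the set from Theorem~\ref{thm:between}.
\item Let $U$ be the set of edges that lie in more than $t/4$ of the sets $U_i$.
\item Apply Theorem~\ref{thm:forest} with the system $\bigcup_i\calB_i$, the set $E'=E\setminus U$, and $F_0=\emptyset$. Return the resulting forest $F^+$.
\end{enumerate}
Since $t=\tO(1)$, this takes $\tO(1)$ rounds.

\medskip\noindent\textbf{Correctness analysis.} We have $w(U_i)\le\eps W(F_i)/32\le W(F)/16$ for every $i$. So $w(U)\le W(F)/4$, and Theorem~\ref{thm:forest}(a) gives $W(F^+)\le W(F)/2$.

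Fix a small cut $S$. Call an index $i$ \emph{good} if $|F_i\cap\partial S|\le6\alpha$. By Theorem~\ref{thm:many} and $\mu\le\lambda$, the average of $|F_i\cap\partial S|$ is at most $3\alpha$. So at least $t/2$ indices are good. For each good $i$, the set $\partial S\setminus U_i$ is $(r_1,r_1\mu)$-covered by $\calB_i$.

An edge outside $U$ lies in $U_i$ for at most half of the good indices. Thus, for any set of edges outside $U$, there is a good $i$ such that $U_i$ contains at most half of them. Repeating this choice, we find at most $L+1$ good indices such that every edge outside $U$ avoids $U_i$ for one of them.

Hence $\partial S\setminus U$ is $\big(r_1(L+1),\,r_1(L+1)\mu\big)$-covered. The forest $F^+$ avoids $U$. Summing Theorem~\ref{thm:forest}(b) over the cover gives $|F^+\cap\partial S|\le2\Gamma r_1(L+1)\le k^*$.
\end{proof}

\begin{lemma}\label{lem:trees}
Given $\mu\le\lambda$, one can compute $\tO(1)$ spanning trees in $\tO(1)$ rounds such that, for every small cut $S$, they have on average at most $(2+16\eps)w(\partial S)/\lambda$ edges in $\partial S$.
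\end{lemma}
\begin{proof}
The empty forest is $k^*$-thin and has $W(\emptyset)=w(E)\le2^L$. Apply Lemma~\ref{lem:grow} $L+1$ times. Weights are integers, so the result is a $k^*$-thin forest $F$ with $W(F)=0$. Now apply Theorem~\ref{thm:many}. Its forests have $W(F_i)=0$. Since $G$ is connected, they are spanning trees.
\end{proof}

We can now prove the two theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\alpha=2$ and $\eps=1/100$. Start with $\mu=1$; we maintain $\mu\le\lambda$. Compute the trees of Lemma~\ref{lem:trees}, and apply Theorem~\ref{thm:GZ}(c) to each. If the lightest cut found has weight at most $2\mu$, return it. Otherwise, double $\mu$ and repeat.

Suppose $\lambda\le2\mu$. Then a minimum cut is small, and the trees have on average at most $2.16$ edges in it. So it $2$-respects one of the trees. We therefore find a cut of weight $\lambda$ and return it.

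Suppose instead that $\lambda>2\mu$. Then nothing is returned, and doubling preserves $\mu\le\lambda$. The algorithm thus ends after at most $L+1$ repetitions with a minimum cut.

The cut is specified by one or two tree edges. Each node finds its side from the parity of the number of these edges above it, using Theorem~\ref{thm:GZ}(a). The CONGEST and PRAM bounds follow from Theorem~\ref{thm:sim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
Compute $\lambda$ by Theorem~\ref{thm:main}. Then apply Lemma~\ref{lem:trees} with $\mu=\lambda$, with $\lceil\alpha\rceil$ in place of $\alpha$, and with $1/\max\{100,\lceil16/\eps\rceil\}$ in place of $\eps$.
\end{proof}

\end{document}
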